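\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathtools,hyperref}
\usepackage[margin=1.05in]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ass}[thm]{Assumption}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sf}{\mathbb{S}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\Ch}{\mathcal{C}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Nn}{\mathcal{N}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ran}{Ran}
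\DeclareMathOperator{\Index}{Index}

\title{Levinson's theorem and the Rydberg series\\ of atoms and molecules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We derive Rydberg's formula from the many-electron Schr\"odinger operator of an arbitrary neutral or positively charged atom or molecule with fixed nuclei. The quantum defects exist, and they are the eigenphases of the electron--ion scattering matrix at the ionisation threshold. We also prove the formula of multichannel quantum defect theory for the scattering matrix below an excited threshold. For one electron in a non-radial potential with an attractive Coulomb tail, we obtain Levinson's theorem as an index pairing, although there are infinitely many bound states.
\end{abstract}

\parindent=0in
\parskip=0.06in

\section{Introduction}

Levinson's theorem \cite{Lev} counts bound states using scattering data. For a rapidly decaying radial potential with no zero energy resonance, the number of bound states in a given partial wave is
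\[
\frac1\pi\big(\delta(0)-\delta(\infty)\big),
\]
where $\delta$ is the phase shift. An atom has infinitely many bound states, and no such count is possible. The levels are instead observed to form series which obey Rydberg's formula \cite{Ryd}
\begin{equation}\label{eq:rydberg}
E_n=\Sigma-\frac{Q^2}{(n-\mu+o(1))^2},\qquad n\to\infty .
\end{equation}
Here $\Sigma$ is the ionisation threshold, $Q$ is the charge of the residual ion, and $\mu$ is called the quantum defect of the series. The substitute for Levinson's theorem is Seaton's relation $\pi\mu=\delta(\Sigma)$ between the quantum defect and the phase shift at threshold \cite{Se58}.

In this paper we prove both statements for the full Coulomb Hamiltonian $H$ of any neutral or positively charged atom or molecule with fixed nuclei. The Pauli principle is included, and we make no assumption on symmetry, on the degeneracy of the ion, or on the absence of threshold eigenvalues. The electron--ion scattering matrix has a limit $S(\Sigma)$ at threshold. We show that when $\nu$ is large and $\e^{-2\pi i\nu}$ stays away from the spectrum of $S(\Sigma)$, the number of eigenvalues of $H$ below $\Sigma-Q^2/\nu^2$ is exactly
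\begin{equation}\label{eq:count}
\Nn\Big(\Sigma-\frac{Q^2}{\nu^2}\Big)=m\sum_{1\le n<\nu}n^2+\xi(\nu).
\end{equation}
Here $m$ is twice the degeneracy of the ground state of the ion. The function $\xi$ is an integer-valued step function of period one, whose jumps away from the integers are the multiplicities of the eigenvalues of $S(\Sigma)$. Thus every eigenvalue $\e^{2\pi i\mu}\ne1$ of $S(\Sigma)$ produces a series \eqref{eq:rydberg}, and all other levels are asymptotically hydrogenic.

If $\Sigma$ is instead an excited level of the ion, the series lie in the continuum. We prove that the scattering matrix at the energy $\lambda=\Sigma-Q^2/\nu^2$ then has the form
\begin{equation}\label{eq:mqdt}
S(\lambda)=S_{oo}-S_{oc}\big(S_{cc}-\e^{-2\pi i\nu}\big)^{-1}S_{co}+o(1),
\end{equation}
where the operators on the right are the blocks of $S(\Sigma)$ for the channels which are open and closed below $\Sigma$. Finally, for one electron in the potential $-2Q/|x|+O(|x|^{-3/2-\eps})$ we determine $\xi$ completely from scattering data. It is the index pairing
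\begin{equation}\label{eq:pairing}
\xi(\theta)=\langle[S_\theta],[D_+]\rangle
\end{equation}
of the generator $D_+$ of dilations on the half-line with a $K$-theory class built from $S$.

The topological approach to Levinson's theorem is due to Kellendonk and Richard \cite{KR,Ri}. Alexander and Rennie \cite{AR} expressed the theorem as a pairing with $[D_+]$, and \cite{Al,ANRR,ACLR} extend this to resonances and to spectral flow. These works concern one particle with finitely many bound states. Inoue and Richard \cite{IR} treat infinitely many bound states for explicit inverse square models on the half-line.

The relation $\pi\mu=\delta(\Sigma)$ and Equation \eqref{eq:mqdt} are the basic formulae of quantum defect theory, and are due to Seaton and Gailitis \cite{Se58,Ga,Se83}; see also \cite{Ro}. They are derived there for a radial equation or a finite system of coupled radial equations. For the many-electron operator, Zhislin \cite{Zh} proved that there are infinitely many eigenvalues, and Vugalter and Zhislin \cite{VZ} obtained asymptotics for the counting function. We are not aware of an earlier proof that the quantum defects of a many-electron atom exist.

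More is known above the threshold. Low energy scattering by slowly decaying attractive potentials was analysed in \cite{Y82,FS,DS}, and recently in \cite{IT}. Skibsted and Wang \cite{SW} study the resolvent and scattering matrix of many-body operators at two-cluster thresholds by reduction to a one-body operator. Our reduction is in the same spirit, and the existence of $S(\Sigma)$ is close to their results. The threshold resolvent estimates for attractive Coulomb tails in this literature avoid the half-line on which the eigenvalues lie. We obtain the resolvent on that half-line, and recognise in the result the operator which Pushnitski \cite{P01} used to describe the spectral flow of the scattering matrix.

Our results have three limitations. For two or more electrons we do not express the additive constant in $\xi$ through scattering data, since this would involve all energies, including those of multiple ionisation. We give no rate of convergence in \eqref{eq:rydberg}. The thresholds we treat are the discrete eigenvalues of the ion.

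The paper is organised as follows. Section \ref{sec:prelim} fixes notation and collects the facts we need about Coulomb scattering and eigenvalue counting. In Section \ref{sec:main} we prove \eqref{eq:count} and \eqref{eq:mqdt} and deduce Rydberg's formula. In Section \ref{sec:pairing} we prove \eqref{eq:pairing}.

\section{Preliminaries on scattering theory}\label{sec:prelim}

\subsection{Standing assumptions and notation}

We use Rydberg units. Let $\mathfrak h=L^2(\R^3,\C^2)$ and $\mathcal F_N=\bigwedge^N\mathfrak h$. For nuclei of charges $Z_k>0$ at finitely many points $p_k\in\R^3$, the Hamiltonian of $N$ electrons is the self-adjoint operator
\[
H_N=\sum_{j=1}^N\Big(-\Delta_{x_j}-\sum_k\frac{2Z_k}{|x_j-p_k|}\Big)+\sum_{i<j}\frac{2}{|x_i-x_j|}
\quad\text{on }\mathcal F_N .
\]

\begin{ass}\label{ass}
We assume that $N\ge2$ and $Q:=\sum_kZ_k-(N-1)>0$.
\end{ass}

We write $H=H_N$, $\Hh=\mathcal F_N$ and $R(z)=(H-z)^{-1}$, and let $\Nn(\lambda)$ be the number of eigenvalues of $H$ below $\lambda$, counted with multiplicity. The following facts are standard \cite{Zh,HS}. The ion $H_{N-1}$ has infinitely many distinct eigenvalues $\Sigma_1<\Sigma_2<\cdots$ below its essential spectrum. They have finite multiplicity and exponentially decaying eigenfunctions. The essential spectrum of $H$ is $[\Sigma_1,\infty)$.

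Fix $b\ge1$, put $\Sigma=\Sigma_b$, and let $\Pi$ be the spectral projection of $H_{N-1}$ for $\{\Sigma_1,\dots,\Sigma_b\}$. With $\mathcal G_a=\ker(H_{N-1}-\Sigma_a)\otimes\C^2$, the channel space and channel Hamiltonian are
\[
\Ch=\Ran(\Pi\otimes\Id_{\mathfrak h})=\bigoplus_{a\le b}L^2(\R^3,\mathcal G_a),\qquad
H_0=\bigoplus_{a\le b}(H_C+\Sigma_a),\qquad H_C=-\Delta-\frac{2Q}{|x|}.
\]
We denote the resolvents of $H_0$ and $H_C$ by $R_0(z)$ and $R_C(z)$. The eigenvalues of $H_C$ are $-Q^2/n^2$, $n\ge1$, with multiplicity $n^2$. With $\mathcal A$ the orthogonal projection onto antisymmetric functions, define
\[
J=\sqrt N\,\mathcal A:\Ch\to\Hh,\qquad T=HJ-JH_0 .
\]
Note that $J^*\Psi=\sqrt N(\Pi\otimes\Id)\Psi$.

Points of $\R^{3N}$ are written $\mathbf x=(x',x)$ with $x=x_N$, and $\jb x=(1+|x|^2)^{1/2}$. The spaces $L^{2,t}$ and $\Ch^t$ have norm $\|\jb x^tf\|$, and $\Hh^t$ has norm $\|\jb{\mathbf x}^t\Psi\|$. We say that an operator \emph{gains $\rho$ weights} if, for every $t\in\R$, it is bounded from the space of weight $t$ to the space of weight $t+\rho$. A vector is \emph{rapidly decaying} if it has every weight. Throughout, $\gamma\in(\frac34,1)$ is fixed.

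\subsection{The Coulomb resolvent at non-negative energies}

\begin{thm}\label{thm:lap}
Let $V$ be a real function, possibly zero, with $|V(x)|\le C\jb x^{-\rho}$ for some $\rho>\frac32$. As a function with values in the compact operators from $L^{2,\gamma}$ to $L^{2,-\gamma}$, the resolvent $(H_C+V-z)^{-1}$ extends continuously from the open to the closed first quadrant. The boundary value at $\lambda+i0$ tends to zero as $\lambda\to+\infty$.
\end{thm}

At $z=0$ this is the theorem of Fournais and Skibsted \cite{FS}. Elsewhere it is the classical limiting absorption principle for long-range potentials \cite[Chapter 11]{Y10}.

A dilation reduces $H_C$ to the case $Q=1$, which we assume for the rest of this subsection. Writing $f=r^{-1}\sum f_{\ell k}(r)Y_{\ell k}$ in spherical harmonics turns $H_C$ into the operators $-\partial_r^2+\ell(\ell+1)r^{-2}-2r^{-1}$ on $L^2(\R^+)$. We recall the classical description of their resolvents.

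\begin{lemma}[{\cite[Section 2]{Se83}, \cite[Sections 33.14--33.20]{DLMF}}]\label{lem:coulomb}
For each $\ell$ there are real functions $s_\ell(\lambda,r)$ and $c_\ell(\lambda,r)$, jointly continuous for $\lambda>-(\ell+1)^{-2}$ and $r>0$, such that the resolvent in the $\ell$-th partial wave has kernel
\begin{align*}
&\pi\,s_\ell(\lambda,r_<)\,\big(c_\ell+is_\ell\big)(\lambda,r_>)&&\text{at }\lambda+i0,\quad \lambda\ge0,\\
&\pi\,s_\ell(\lambda,r_<)\,\big(c_\ell-\cot(\pi\nu)s_\ell\big)(\lambda,r_>)&&\text{at }\lambda=-\nu^{-2},\quad \nu>\ell+1,\ \nu\notin\Z .
\end{align*}
Here $r_<=\min(r,r')$ and $r_>=\max(r,r')$. At zero energy, in terms of Bessel functions,
\[
s_\ell(0,r)=r^{1/2}J_{2\ell+1}(\sqrt{8r}),\qquad c_\ell(0,r)=-r^{1/2}Y_{2\ell+1}(\sqrt{8r}).
\]
\end{lemma}

For $\lambda\ge0$ define $\Gamma_C(\lambda):L^{2,\gamma}\to L^2(\Sf^2)$ by
\[
\Gamma_C(\lambda)f=\sum_{\ell,k}Y_{\ell k}\int_0^\infty s_\ell(\lambda,r)f_{\ell k}(r)\,\dd r .
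\]
Then $\mathrm{Im}\,R_C(\lambda+i0)=\pi\Gamma_C(\lambda)^*\Gamma_C(\lambda)$, and $\Gamma_C$ diagonalises the absolutely continuous part of $H_C$. The operator $\Gamma_C(\lambda)$ is compact and norm continuous on $[0,\infty)$. Indeed, by Theorem \ref{thm:lap} the norm of its $\ell$-th block is continuous in $\lambda$, and tends to zero locally uniformly as $\ell\to\infty$. Each block is given by the vector $\jb r^{-\gamma}s_\ell(\lambda,\cdot)$, which is weakly continuous with continuous norm, and hence continuous.

We will twice use the substitution
\begin{equation}\label{eq:subst}
r=y^2/8,\qquad u(r)=y^{1/2}\phi(y),\qquad g(y)=y^{3/2}f(r)/16 .
\end{equation}
It transforms the radial equation $-u''+(\ell(\ell+1)r^{-2}-2r^{-1}-\lambda)u=f$ into
\begin{equation}\label{eq:osc}
-\phi''+\Big(\frac{a_\ell}{y^2}-\frac{\lambda y^2}{16}-1\Big)\phi=g,\qquad a_\ell=(2\ell+1)^2-\tfrac14 .
\end{equation}
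Since $\dd r=y\,\dd y/4$, for every real $t$ we have
\begin{equation}\label{eq:weights}
\|\jb y^{2t-1}g\|\le C_t\|\jb r^tf\|,\qquad \|\jb r^tu\|\le C_t\|\jb y^{2t+1}\phi\| .
\end{equation}

\begin{lemma}\label{lem:agmon}
Let $\lambda\ge0$, $t\ge\gamma$ and $f\in L^{2,t}$. If $\Gamma_C(\lambda)f=0$ then $R_C(\lambda+i0)f\in L^{2,t'}$ for all $t'<t-\frac32$.
\end{lemma}
\begin{proof}
For $\lambda>0$ this is known, even for $t'<t-1$; see \cite[Section 30.2]{Ho}. For $\lambda=0$, Equation \eqref{eq:osc} is the equation $(-\Delta-1)\phi=g$ on $\R^4$, restricted to spherical harmonics of degree $2\ell$. Embed the harmonics of degree $\ell$ on $\Sf^2$ isometrically in those of degree $2\ell$ on $\Sf^3$. By Lemma \ref{lem:coulomb}, $R_C(0+i0)$ becomes the outgoing free resolvent on $\R^4$. The condition $\Gamma_C(0)f=0$ says that the Fourier transform of $g$ vanishes on the unit sphere. Now $g$ has weight $2t-1>\frac12$, so Agmon's division theorem \cite[Theorem 3.2]{Ag} shows that $\phi$ has weight $2t-2$. By \eqref{eq:weights}, $u$ has weight $t-\frac32$.
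\end{proof}

\subsection{The scattering operator}

\begin{lemma}\label{lem:J}
The operators $J$ and $J^*$ gain $0$ weights, and $J^*J-\Id$ gains any number of weights. For every $t\in\R$ we have $\|Tf\|_{\Hh^{t+2}}\le C_t\|\jb x^tf\|_{H^1}$, with the Sobolev norm taken in $x$.
\end{lemma}
\begin{proof}
We have $\jb{\mathbf x}^t\le C\jb x^t\jb{x'}^{|t|}$, and every power of $\jb{x'}$ is bounded on the range of $\Pi$. This proves the claim for $J$, and the claim for $J^*$ follows by duality.

On $\mathcal F_{N-1}\otimes\mathfrak h$ we have $N\mathcal A=\Id-\sum_{j<N}\mathsf t_j$, where $\mathsf t_j$ exchanges electrons $j$ and $N$. For $f,g\in\Ch$ and any $t\ge0$,
\[
|\langle f,\mathsf t_jg\rangle|\le\|\jb x^{-t}\jb{x_j}^tf\|\,\|\jb x^{-t}\jb{x_j}^tg\|\le C_t\|f\|_{\Ch^{-t}}\|g\|_{\Ch^{-t}},
\]
which proves the claim for $J^*J-\Id$.

Finally, $Tf=\sqrt N\mathcal A(If)$, where $I$ is the function
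\[
I(\mathbf x)=\sum_{j<N}\Big(\frac2{|x-x_j|}-\frac2{|x|}\Big)-\sum_kZ_k\Big(\frac{2}{|x-p_k|}-\frac2{|x|}\Big).
\]
For $|x|\ge1$ we have $\big||x-p|^{-1}-|x|^{-1}\big|\le|p||x|^{-2}(1+|p||x-p|^{-1})$. Therefore
\[
|I(\mathbf x)|\le C\jb{x'}^2\jb x^{-2}\Big(1+\frac1{|x|}+\sum_{j<N}\frac1{|x-x_j|}+\sum_k\frac1{|x-p_k|}\Big),
\]
and Hardy's inequality in $x$ gives the estimate for $T$.
\end{proof}

The wave operators
\[
W_\pm=\mathop{\text{s-lim}}_{t\to\pm\infty}\e^{itH}J\e^{-itH_0}P_{ac}(H_0)
\]
exist and are isometric on the absolutely continuous subspace of $H_0$ \cite{Do}. The scattering operator $S=W_+^*W_-$ commutes with $H_0$. We diagonalise $H_0$ with
\[
\Gamma(\lambda)=\bigoplus_{a\le b,\ \Sigma_a\le\lambda}\Gamma_C(\lambda-\Sigma_a),
\]
so that $S$ becomes a family of operators $S(\lambda)$ on the sum of the corresponding spaces $L^2(\Sf^2,\mathcal G_a)$. For $\lambda<\Sigma_{b+1}$ this is the physical electron--ion scattering matrix, with the explicit phases of pure Coulomb scattering removed. Given Lemma \ref{lem:J}, smooth scattering theory in two Hilbert spaces provides the following formula.

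\begin{thm}[{\cite[Sections 2.8, 5.5 and 5.7]{Y92}}]\label{thm:stat}
Let $\mathcal I\subset(\Sigma_1,\infty)$ be an open interval containing no $\Sigma_a$ and no eigenvalue of $H_0$. Suppose that $R(z):\Hh^\gamma\to\Hh^{-\gamma}$ extends norm continuously from the upper half-plane to $\mathcal I$. Then for almost every $\lambda\in\mathcal I$,
\[
S(\lambda)=\Id-2\pi i\,\Gamma(\lambda)\,T^*\big(J-R(\lambda+i0)T\big)\Gamma(\lambda)^* .
\]
\end{thm}

On such intervals we always use the continuous representative on the right hand side.

\subsection{Counting eigenvalues}

Let $U$ be a self-adjoint unitary, and let $M$ be an invertible self-adjoint operator with $M-U$ compact. With $\chi_+$ the characteristic function of $(0,\infty)$, define
\[
\Xi(M)=\Index\big(\chi_+(U):\Ran\chi_+(M)\to\Ran\chi_+(U)\big).
\]
In finite dimensions this is the number of positive eigenvalues of $M$ minus that of $U$. The function $\Xi$ is locally constant. Along a path which passes through non-invertible operators, it changes by the net number of eigenvalues crossing zero upwards. We write $n_-$ for the number of negative eigenvalues. The next lemma is a known form of the Birman--Schwinger principle \cite{GM,P09}.

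\begin{lemma}\label{lem:BS}
Let $A$ be self-adjoint, invertible and bounded below, with positive essential spectrum. Let $v$ be bounded with $v|A|^{-1/2}$ compact. If $M=U+vA^{-1}v^*$ is invertible then so is $A+v^*Uv$, and
\[
n_-(A+v^*Uv)=n_-(A)+\Xi(M).
\]
\end{lemma}
\begin{proof}
The block operator $\left(\begin{smallmatrix}A&v^*\\v&-U\end{smallmatrix}\right)$ is congruent to both $(A+v^*Uv)\oplus(-U)$ and $A\oplus(-M)$. This proves invertibility, and proves the formula when $U$ acts on a finite dimensional space. In general replace $v$ by $P_jv$, where the $P_j$ are finite rank projections commuting with $U$ and converging strongly to $\Id$. Neither side changes when $j$ is large.
\end{proof}

\section{The spectrum near an ionisation threshold}\label{sec:main}

We now state the main theorem. Above $\Sigma=\Sigma_b$ the scattering matrix acts on $\mathcal P_o\oplus\mathcal P_c$, where
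\[
\mathcal P_o=\bigoplus_{a<b}L^2(\Sf^2,\mathcal G_a),\qquad \mathcal P_c=L^2(\Sf^2,\mathcal G_b).
\]
Just below $\Sigma$ it acts on $\mathcal P_o$.

\begin{thm}\label{thm:main}
Suppose that Assumption \ref{ass} holds.
\begin{enumerate}
\item As $\lambda\downarrow\Sigma$, the scattering matrix converges in norm to a unitary $S(\Sigma)$, and $S(\Sigma)-\Id$ is compact.
\item Let $b=1$ and $m=\dim\mathcal G_1$. There is a locally constant function
\[
\xi:\{\nu\in\R:\e^{-2\pi i\nu}\notin\sigma(S(\Sigma))\}\to\Z
\]
of period one, which increases by $\dim\ker(S(\Sigma)-\e^{-2\pi i\nu})$ across each non-integer $\nu$, with the following property. For every $\eta>0$ and all sufficiently large $\nu$ with $\dist(\e^{-2\pi i\nu},\sigma(S(\Sigma)))\ge\eta$, the number $\Sigma-Q^2/\nu^2$ is not an eigenvalue of $H$, and
\[
\Nn\Big(\Sigma-\frac{Q^2}{\nu^2}\Big)=m\sum_{1\le n<\nu}n^2+\xi(\nu).
\]
\item Let $b\ge2$, and let $S_{oo},S_{oc},S_{co},S_{cc}$ be the blocks of $S(\Sigma)$. For every $\eta>0$,
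\[
\Big\|S\Big(\Sigma-\frac{Q^2}{\nu^2}\Big)-S_{oo}+S_{oc}\big(S_{cc}-\e^{-2\pi i\nu}\big)^{-1}S_{co}\Big\|\to0
\]
as $\nu\to\infty$ with $\dist(\e^{-2\pi i\nu},\sigma(S_{cc}))\ge\eta$.
\end{enumerate}
\end{thm}

The proof has four steps. We first determine the Coulomb resolvent just below zero. We then reduce $H$ to an operator on the channel space with a short-range effective potential. Next we express $S(\lambda)$ in terms of this potential and remove any eigenvalue at $\Sigma$. An algebraic lemma then gives all three statements.

\subsection{The Coulomb resolvent below zero}

The resolvent has no limit as the energy increases to zero, but it becomes periodic in $\nu$.

\begin{prop}\label{prop:below}
Fix $\eta>0$. As $\nu\to\infty$ with $\dist(\nu,\Z)\ge\eta$, we have
\[
R_C(-Q^2/\nu^2)=R_C(0+i0)-\pi\big(i+\cot(\pi\nu)\big)\Gamma_C(0)^*\Gamma_C(0)+o(1)
\]
in the norm of operators from $L^{2,\gamma}$ to $L^{2,-\gamma}$.
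\end{prop}
\begin{proof}
We may take $Q=1$ and $\nu\ge1$. The main point is the uniform bound
\begin{equation}\label{eq:uniform}
\|R_C(-\nu^{-2})\|_{L^{2,\gamma}\to L^{2,-\gamma}}\le C_{\gamma,\eta}.
\end{equation}
Put $\omega=1/(4\nu)$ and $\beta=2\gamma-1>\frac12$. Equation \eqref{eq:osc} reads $(L-1)\phi=g$, where
\[
L=-\partial_y^2+a_\ell y^{-2}+\omega^2y^2
\]
is a radial harmonic oscillator, with spectrum $\{n/\nu:n>\ell\}$. By \eqref{eq:weights} it suffices to bound $\jb y^{-\beta}(L-1)^{-1}\jb y^{-\beta}$ uniformly in $\ell$ and $\nu$.

We first move off the real axis by a fraction of the level spacing, and use an energy functional of the kind employed in \cite{Da}. Let $g\in C_c^\infty(\R^+)$ and $\phi=(L-1-i\omega)^{-1}g$, and put $\kappa=\int|g||\phi|$. The imaginary and real parts of $\langle\phi,g\rangle$ give
\begin{equation}\label{eq:energy}
\omega\|\phi\|^2\le\kappa,\qquad \|\phi'\|^2+\omega^2\|y\phi\|^2\le\|\phi\|^2+\kappa\le2\kappa/\omega .
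\end{equation}
Define
\[
F=|\phi'|^2+(1-a_\ell y^{-2}-\omega^2y^2)|\phi|^2,\qquad w(y)=1-(1+y)^{1-2\beta}.
\]
The function $w$ is concave and increasing with $w(0)=0$, so $0\le yw'\le w\le1$. The equation for $\phi$ gives
\begin{align*}
(wF)'={}&w'\big(|\phi'|^2+|\phi|^2\big)+a_\ell y^{-3}(2w-yw')|\phi|^2\\
&-\omega^2y(2w+yw')|\phi|^2-2w\,\mathrm{Re}\big(\overline{\phi'}(g+i\omega\phi)\big).
\end{align*}
The term containing $a_\ell$ is non-negative. Also $wF$ vanishes at both ends, since $\phi$ is a multiple of the regular solution near $0$ and has Gaussian decay. Integrating and using \eqref{eq:energy}, we find
\[
\int w'\big(|\phi'|^2+|\phi|^2\big)\le3\omega\|\omega y\phi\|\|\phi\|+2\omega\|\phi\|\|\phi'\|+2\int|g||\phi'|
\le C\int|g|\big(|\phi|+|\phi'|\big).
\]
As $w'$ is comparable to $\jb y^{-2\beta}$, the Cauchy--Schwarz inequality and \eqref{eq:energy} yield
\[
\|\jb y^{-\beta}\phi\|\le C\|\jb y^\beta g\|,\qquad \omega\|\phi\|^2\le C\|\jb y^\beta g\|^2 ,
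\]
with $C$ independent of $\ell$ and $\nu$. To return to the real axis, put $\mathcal R=(L-1-i\omega)^{-1}$ and use
\[
(L-1)^{-1}=\mathrm{Re}\,\mathcal R+\omega^2\,\mathcal R^*(L-1)^{-1}\mathcal R,\qquad \|(L-1)^{-1}\|\le\frac\nu\eta=\frac1{4\omega\eta}.
\]
This proves \eqref{eq:uniform}, for every $\gamma\in(\frac34,1)$.

Now let $D_\nu$ be the difference between the left hand side and the first two terms on the right in the statement, multiplied on both sides by $\jb x^{-\gamma}$. The operators $D_\nu$ are self-adjoint and uniformly bounded. By Lemma \ref{lem:coulomb}, $\langle f,D_\nu g\rangle\to0$ when $f$ and $g$ are finite sums of partial waves with compact support in $r>0$. Hence $D_\nu\to0$ weakly.

Choose $\gamma'\in(\frac34,\gamma)$. By \eqref{eq:uniform} for $\gamma'$ and local elliptic regularity, the functions $R_C(-\nu^{-2})\jb x^{-\gamma}f$ with $\|f\|\le1$ are bounded in $L^{2,-\gamma'}$ and in $H^2_{loc}$, uniformly in $\nu$. So the $D_\nu$ map the unit ball into one compact set. Given $\eps>0$, there is then a finite rank projection $P$ with $\|(\Id-P)D_\nu\|\le\eps$ for all $\nu$. By self-adjointness $\|D_\nu\|\le\|PD_\nu P\|+2\eps$, and so $\|D_\nu\|\to0$.
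\end{proof}

\subsection{Reduction to one electron}

Because of the Pauli principle, $J$ is not an isometry and need not be injective. We therefore do not project onto its range. Instead we raise the energy of the channels and treat the change as a perturbation. Fix
\[
\Lambda=\Sigma_{b+1}-\Sigma_1+Q^2+1 .
\]

\begin{lemma}\label{lem:ims}
For each $\eps>0$ there is a compact operator $K\ge0$ with $H+\Lambda JJ^*\ge\Sigma_{b+1}-\eps-K$.
\end{lemma}
\begin{proof}
For large $\varrho$, take smooth real functions $\chi_0,\dots,\chi_N$ on $\R^{3N}$ with $\sum\chi_j^2=1$ and $|\nabla\chi_j|\le C/\varrho$. We require that $\chi_0$ be symmetric with compact support, and that for $j\ge1$ the function $\chi_j$ be supported in $\{|x_j|\ge\varrho\}$. We also require that permutations of the electrons permute $\chi_1,\dots,\chi_N$ accordingly. For a unit vector $\Psi$ in the domain of $H$, the IMS localisation formula gives
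\[
\langle\Psi,H\Psi\rangle\ge\langle\chi_0\Psi,H\chi_0\Psi\rangle+N\langle\chi_N\Psi,H\chi_N\Psi\rangle-C\varrho^{-2}.
\]
The function $\chi_N\Psi$ is antisymmetric in the first $N-1$ electrons. We drop the kinetic energy and the repulsion of the last electron, and use $H_{N-1}\ge\Sigma_{b+1}-\Lambda\Pi$, to obtain
\[
\langle\chi_N\Psi,H\chi_N\Psi\rangle\ge\Sigma_{b+1}\|\chi_N\Psi\|^2-\Lambda\|(\Pi\otimes\Id)\chi_N\Psi\|^2-C\varrho^{-1}.
\]
Since $|\chi_N(x',x)-\chi_N(0,x)|\le C|x'|/\varrho$ and $\Pi|x'|$ is bounded,
\[
N\|(\Pi\otimes\Id)\chi_N\Psi\|^2\le\|J^*\Psi\|^2+C\varrho^{-1}.
\]
Thus $H+\Lambda JJ^*\ge\Sigma_{b+1}-C\varrho^{-1}-K$, where $K=\chi_0(H-\Sigma_{b+1})_-\chi_0$ is formed from the negative part of $H-\Sigma_{b+1}$. This operator is compact because $\chi_0$ has compact support.
\end{proof}

Take $\eps=(\Sigma_{b+1}-\Sigma)/4$. Choose a finite dimensional space $\Ch_{fin}\subset\Hh$ of smooth compactly supported functions whose projection $P_{fin}$ satisfies $K\le\|K\|P_{fin}+\eps$. From now on we replace $\Ch$ by $\Ch\oplus\Ch_{fin}$. On the new summand the weights are trivial, $H_0=\Sigma+1$, and $J$ is $(\|K\|/\Lambda)^{1/2}$ times the inclusion. This leaves $W_\pm$ and Lemma \ref{lem:J} unchanged. For some small $\delta\in(0,1)$ we now have
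\[
H':=H+\Lambda JJ^*\ge\Sigma+\delta,\qquad H_0+\Lambda\ge\Sigma+\delta .
\]

\begin{defn}
For $|z-\Sigma|<\delta$ let $R'(z)=(H'-z)^{-1}$, and define on $\Ch$
\[
X(z)=J^*R'(z)J,\qquad X_0(z)=(H_0+\Lambda-z)^{-1},\qquad V(z)=\Lambda^2\big(X_0(z)-X(z)\big).
\]
We call $V(z)$ the effective potential. For $z\notin\sigma(H_0)$ we put $G(z)=R_0(z)+\Lambda^{-1}$.
\end{defn}

These definitions are made so that
\begin{equation}\label{eq:effective}
G(z)^{-1}=\Lambda\big(\Id-\Lambda X_0(z)\big),\qquad G(z)^{-1}+V(z)=\Lambda\big(\Id-\Lambda X(z)\big).
\end{equation}

\begin{lemma}\label{lem:V}
For $|z-\Sigma|<\delta$, the operator $R'(z)$ gains $0$ weights and $V(z)$ gains $2$ weights, and both depend continuously on $z$ in the corresponding norms. The operator $V(z):\Ch^{-\gamma}\to\Ch^\gamma$ is compact, and it is symmetric for real $z$.
\end{lemma}
\begin{proof}
Fix $t\ge0$ and conjugate $H'$ by $\jb{\eps\mathbf x}^t$. The Laplacian changes by a first order operator with coefficients $O(\eps)$, and the finite rank part of $JJ^*$ changes by $O(\eps)$. For the rest of $JJ^*$ we use
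\[
\big|\jb{\eps\mathbf x}^{\pm t}\jb{\eps x}^{\mp t}-1\big|\le C\eps\jb{x'}^{t+1},
\]
which gives $\jb{\eps\mathbf x}^{\pm t}J\jb{\eps x}^{\mp t}=J+O(\eps)$. So for small $\eps$ the conjugate of $H'-z$ is invertible, locally uniformly in $z$. Hence $R'(z)$ is bounded on $\Hh^t$, and on $\Hh^{-t}$ by duality. The same argument shows that $X_0(z)$ is bounded from $\Ch^t$ to the Sobolev space of order two and weight $t$, for all $t\in\R$. Continuity in $z$ follows from the resolvent identity.

With $T'=T+\Lambda J(J^*J-\Id)$ we have $(H'-z)J=J(H_0+\Lambda-z)+T'$. Hence $R'J=(J-R'T')X_0$, and
\[
V(z)=\Lambda^2\big(\Id-J^*J+J^*R'(z)T'\big)X_0(z).
\]
By Lemma \ref{lem:J} this gains $2$ weights. It is compact from $\Ch^{-\gamma}$ to $\Ch^\gamma$ because $2\gamma<2$, and because the Sobolev space of order two and weight $t$ embeds compactly in that of order one and any smaller weight. Symmetry is clear from the definition.
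\end{proof}

For real $\lambda$ near $\Sigma$ we factorise the effective potential. Let $\widetilde V_\pm(\lambda)$ be the positive and negative parts of the compact self-adjoint operator $\jb x^\gamma V(\lambda)\jb x^\gamma$, and put
\[
v(\lambda)=\begin{pmatrix}\widetilde V_+(\lambda)^{1/2}\\ \widetilde V_-(\lambda)^{1/2}\end{pmatrix}\jb x^{-\gamma},\qquad U=\begin{pmatrix}\Id&0\\0&-\Id\end{pmatrix}.
\]
Then $V(\lambda)=v(\lambda)^*Uv(\lambda)$, and $v(\lambda):\Ch^{-\gamma}\to\Ch\oplus\Ch$ is compact and norm continuous. When $\lambda$ is not an eigenvalue of $H_0$ we define
\begin{equation}\label{eq:M}
M(\lambda)=U+v(\lambda)G(\lambda+i0)v(\lambda)^*,\qquad \Phi(\lambda)=\sqrt\pi\,\Gamma(\lambda)v(\lambda)^* .
\end{equation}
The operators $M(\lambda)-U$ and $\Phi(\lambda)$ are compact, and $\mathrm{Im}\,M(\lambda)=\Phi(\lambda)^*\Phi(\lambda)$. Moreover $M(\lambda)$ is invertible exactly when $\Id+G(\lambda+i0)V(\lambda)$ is invertible on $\Ch^{-\gamma}$.

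\subsection{The scattering matrix and threshold eigenvalues}

\begin{lemma}\label{lem:S}
Let $\lambda>\Sigma_1$ be close to $\Sigma$, and neither equal to $\Sigma$ nor an eigenvalue of $H_0$. If $M(\lambda)$ is invertible then Theorem \ref{thm:stat} applies near $\lambda$, and
\[
S(\lambda)=\Id-2i\,\Phi(\lambda)M(\lambda)^{-1}\Phi(\lambda)^* .
\]
\end{lemma}
\begin{proof}
Let $z$ be near $\lambda$ with $\mathrm{Im}\,z>0$. Write $h=H_0-z$, $Y=J^*RJ$ and $\tau=V(\Id+GV)^{-1}$. Since $H=H'-\Lambda JJ^*$, the resolvent identity gives
\[
\Id+\Lambda Y=(\Id-\Lambda X)^{-1},\qquad R=R'+\Lambda R'J(\Id+\Lambda Y)J^*R' .
\]
By \eqref{eq:effective}, the first identity says that
\[
Y=R_0-G\tau G .
\]
The operator $\tau:\Ch^{-\gamma}\to\Ch^\gamma$ extends continuously to the real axis near $\lambda$. By Theorem \ref{thm:lap} and Lemma \ref{lem:V}, so does $R:\Hh^\gamma\to\Hh^{-\gamma}$. Thus Theorem \ref{thm:stat} applies.

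From $T=(H-z)J-Jh$ we get $J-RT=RJh$ and $T^*RJ=J^*J-hY$. As $X_0hG=\Lambda^{-1}$, it follows that
\[
X_0T^*(J-RT)X_0=X_0(J^*J-\Id)hX_0+\Lambda^{-2}\tau .
\]
Every term is continuous from $\Ch^{-\gamma}$ to $\Ch^\gamma$ as $z\to\lambda+i0$. At $z=\lambda$ we have $\Gamma X_0=\Lambda^{-1}\Gamma$ and $hX_0\Gamma^*=0$, so that $\Gamma T^*(J-RT)\Gamma^*=\Gamma\tau\Gamma^*$. Since $\tau(\lambda+i0)=v^*M(\lambda)^{-1}v$, the formula follows.
\end{proof}

The operator $M(\Sigma)$ may fail to be invertible. We show that the only obstruction is a finite dimensional space of eigenfunctions, which can be removed.

\begin{lemma}\label{lem:threshold}
The space $\mathcal E$ of rapidly decaying solutions of $H\Psi=\Sigma\Psi$ is finite dimensional. If $\mathcal E=0$ then $M(\Sigma)$ is invertible.
\end{lemma}
\begin{proof}
All operators in this proof are evaluated at $\Sigma+i0$. By continuity, $\Lambda(\Id-\Lambda X_0)$ is still a left and right inverse of $G$ on $\Ch^\gamma$.

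If $\Psi\in\mathcal E$ then $\Psi=\Lambda R'Ju$ with $u=J^*\Psi$, so $\Psi$ is determined by $u$. We have $u=\Lambda Xu$, and \eqref{eq:effective} gives $u=-GVu$. Since $GV$ is compact on $\Ch^{-\gamma}$, the space $\mathcal E$ is finite dimensional.

Conversely, if $M(\Sigma)$ is not invertible then there is $0\ne u\in\Ch^{-\gamma}$ with $u=-GVu$. Put $f=Vu$. Then $\langle f,u\rangle$ is real, while its imaginary part is $-\pi\|\Gamma(\Sigma)f\|^2$. Hence $\Gamma(\Sigma)f=0$. Suppose that $u\in\Ch^t$ with $t\ge-\gamma$. Then $f\in\Ch^{t+2}$ by Lemma \ref{lem:V}, and Lemma \ref{lem:agmon}, applied in each channel, gives $u\in\Ch^{t+1/4}$. By induction $u$ is rapidly decaying.

By \eqref{eq:effective} we have $u=\Lambda Xu$. So $\Psi=\Lambda R'Ju$ is rapidly decaying, with $J^*\Psi=u\ne0$ and $(H'-\Sigma)\Psi=\Lambda JJ^*\Psi$. Thus $0\ne\Psi\in\mathcal E$.
\end{proof}

Let $P$ be the projection onto $\mathcal E$. Replacing $H$ by $H+P$ moves finitely many eigenvalues from $\Sigma$ to $\Sigma+1$, and changes neither the spectrum below $\Sigma$ nor the wave operators. It adds $P\ge0$ to $H'$ and $PJ$ to $T$. As $P$ has finite rank and rapidly decaying range, Lemmas \ref{lem:J}, \ref{lem:V}, \ref{lem:S} and \ref{lem:threshold} hold for $H+P$ with the same proofs. If $\Psi$ is rapidly decaying and $(H+P-\Sigma)\Psi=0$, then applying $P$ gives $P\Psi=0$, so that $\Psi\in\mathcal E$ and hence $\Psi=0$. We may therefore assume from now on that $M(\Sigma)$ is invertible.

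\subsection{Closing a channel, completion of proof}

The remaining step is algebraic. The correspondence in its second part is the one used in \cite{P01}.

\begin{lemma}\label{lem:algebra}
Let $M=U+A+i\Phi^*\Phi$ be invertible, where $A=A^*$ is compact and $\Phi=(\Phi_o,\Phi_c)$ is compact with values in $\mathcal P_o\oplus\mathcal P_c$. Then $S=\Id-2i\Phi M^{-1}\Phi^*$ is unitary. For $\nu\in\R\setminus\Z$ put
\[
\zeta=\e^{-2\pi i\nu},\qquad M_\nu=M-\big(i+\cot(\pi\nu)\big)\Phi_c^*\Phi_c .
\]
\begin{enumerate}
\item We have $\dim\ker M_\nu=\dim\ker(S_{cc}-\zeta)$. If $\zeta\notin\sigma(S_{cc})$ then $M_\nu$ is invertible and
\[
\Id-2i\Phi_oM_\nu^{-1}\Phi_o^*=S_{oo}-S_{oc}(S_{cc}-\zeta)^{-1}S_{co}.
\]
\item If $\mathcal P_o=0$ then $M_\nu$ is self-adjoint, and $\Xi(M_\nu)$ increases by $\dim\ker(S-\e^{-2\pi i\nu})$ across each non-integer $\nu$.
\end{enumerate}
\end{lemma}
\begin{proof}
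Unitarity follows from $M-M^*=2i\Phi^*\Phi$. Put $\alpha=i+\cot(\pi\nu)=2i/(1-\zeta)$. Then $M^{-1}M_\nu=\Id-\alpha M^{-1}\Phi_c^*\Phi_c$, and
\[
\Id-\alpha\Phi_cM^{-1}\Phi_c^*=\frac{S_{cc}-\zeta}{1-\zeta}.
\]
These two operators have the form $\Id-BC$ and $\Id-CB$, so their kernels have the same dimension. When they are invertible,
\[
M_\nu^{-1}=M^{-1}+2iM^{-1}\Phi_c^*(S_{cc}-\zeta)^{-1}\Phi_cM^{-1},
\]
which gives the first statement.

If $\mathcal P_o=0$ then $M_\nu=U+A-\cot(\pi\nu)\Phi^*\Phi$, whose derivative in $\nu$ is $\pi\sin(\pi\nu)^{-2}\Phi^*\Phi$. A vector in $\ker M_\nu\cap\ker\Phi$ lies in $\ker M$, and so is zero. The derivative is thus positive definite on $\ker M_\nu$, and exactly $\dim\ker M_\nu$ eigenvalues cross zero, all of them upwards.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The operators $M(\lambda)$ and $\Phi(\lambda)$ are norm continuous from the right at $\Sigma$, and $M(\Sigma)$ is invertible. By Lemma \ref{lem:S}, as $\lambda\downarrow\Sigma$ the scattering matrix converges to
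\[
S(\Sigma)=\Id-2i\Phi(\Sigma)M(\Sigma)^{-1}\Phi(\Sigma)^*.
\]
This proves the first statement.

Apply Lemma \ref{lem:algebra} with $M=M(\Sigma)$ and $\Phi=\Phi(\Sigma)$. Let $\lambda=\Sigma-Q^2/\nu^2$, where $\nu\to\infty$ with $\dist(\e^{-2\pi i\nu},\sigma(S_{cc}))\ge\eta$. Since $\mathcal P_c$ is infinite dimensional we have $1\in\sigma(S_{cc})$, so $\nu$ stays away from $\Z$. The operators $M_\nu^{-1}$ are uniformly bounded, because $\e^{-2\pi i\nu}$ ranges over a compact set on which $M_\nu$ is invertible. We use Proposition \ref{prop:below} in the channel $a=b$, and Theorem \ref{thm:lap} in the channels $a<b$. Together with the continuity of $v$, they give
\begin{equation}\label{eq:limit}
M(\lambda)=M_\nu+o(1),\qquad \Phi(\lambda)=\Phi_o+o(1)
\end{equation}
in norm. So for large $\nu$ the operator $M(\lambda)$ is invertible, with $M(\lambda)^{-1}=M_\nu^{-1}+o(1)$. For $b\ge2$, the third statement now follows from Lemmas \ref{lem:S} and \ref{lem:algebra}.

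Let $b=1$, and define $\xi(\nu)=\Xi(M_\nu)$. This function has period one, and its jumps are given by Lemma \ref{lem:algebra}. By \eqref{eq:limit}, the segment from $M(\lambda)$ to $M_\nu$ consists of invertible self-adjoint operators when $\nu$ is large. Hence $\Xi(M(\lambda))=\xi(\nu)$.

Since $H-\lambda=(H'-\lambda)-\Lambda JJ^*$ and $H'-\lambda>0$, the usual Birman--Schwinger principle shows that $H-\lambda$ and $\Id-\Lambda X(\lambda)$ have the same numbers of negative and of zero eigenvalues. By \eqref{eq:effective} and Lemma \ref{lem:BS} with $A=G(\lambda)^{-1}$, there are no zero eigenvalues, and
\[
\Nn(\lambda)=n_-\big(G(\lambda)^{-1}+V(\lambda)\big)=n_-\big(G(\lambda)^{-1}\big)+\xi(\nu).
\]
Finally $G(\lambda)^{-1}=\Lambda(H_0-\lambda)X_0(\lambda)$ with $X_0(\lambda)>0$, so that
\[
n_-\big(G(\lambda)^{-1}\big)=n_-(H_0-\lambda)=m\sum_{1\le n<\nu}n^2.\qedhere
\]
\end{proof}

For $E<\Sigma_1$ we call $\nu(E)=Q(\Sigma_1-E)^{-1/2}$ the effective quantum number.

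\begin{cor}[Rydberg's formula and Seaton's theorem]\label{cor:rydberg}
Suppose that Assumption \ref{ass} holds, and let $\e^{2\pi i\mu}\ne1$ be an eigenvalue of $S(\Sigma_1)$ of multiplicity $d$. For every small $\eps>0$ and all sufficiently large $n$, exactly $d$ eigenvalues $E$ of $H$ satisfy $|\nu(E)-(n-\mu)|<\eps$. Conversely, as $E\uparrow\Sigma_1$ through eigenvalues of $H$, the distance from $\e^{-2\pi i\nu(E)}$ to $\sigma(S(\Sigma_1))$ tends to zero.
\end{cor}
\begin{proof}
For the first claim, subtract the counting formulae at $\nu=n-\mu\pm\eps$. The second claim is contained in the second part of Theorem \ref{thm:main}.
\end{proof}

For an atom with its nucleus at the origin, we may fix the total orbital angular momentum, the total spin, their third components and the parity. In such a sector only finitely many partial waves occur, and $S(\Sigma_1)$ is a finite matrix.

\begin{cor}\label{cor:atom}
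Suppose that $S(\Sigma_1)$ has size $d$ in a given sector of an atom, with eigenvalues $\e^{2\pi i\mu_1},\dots,\e^{2\pi i\mu_d}$. Apart from finitely many exceptions, the eigenvalues of $H$ below $\Sigma_1$ in this sector form exactly $d$ series
\[
E_{n,j}=\Sigma_1-\frac{Q^2}{(n-\mu_j+o(1))^2},\qquad j=1,\dots,d,\quad n\to\infty .
\]
\end{cor}
\begin{proof}
Choose $\Ch_{fin}$ invariant under $O(3)\times SU(2)$. Every operator in the proof of Theorem \ref{thm:main} is then equivariant, and we may restrict to the sector, keeping $\nu$ away from $\Z$. For large $n$, the eigenvalue $\Sigma_1-Q^2/n^2$ of $H_0$ has multiplicity $d$ in the sector. Since $\xi$ is periodic, each sufficiently high period in $\nu$ contains exactly $d$ eigenvalues of $H$. Those belonging to $\mu_j\notin\Z$ are located as in Corollary \ref{cor:rydberg}. The effective quantum numbers of the others approach $\Z$, and there is one of them for each $\mu_j\in\Z$.
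\end{proof}

For helium $\dim\mathcal G_1=4$. There is one series for each angular momentum $\ell$, with parity $(-1)^\ell$, and each total spin $0$ or $1$. Its quantum defect is, modulo $\Z$, the corresponding threshold phase shift for scattering by $\mathrm{He}^+$ divided by $\pi$.

\section{Levinson's theorem as an index pairing}\label{sec:pairing}

Theorem \ref{thm:main} determines $\xi$ from $S(\Sigma)$ up to an additive integer. For one electron we can follow the scattering matrix to infinite energy and determine this integer too. In this section $Q>0$ and
\begin{equation}\label{eq:one}
H=H_C+V\quad\text{on }L^2(\R^3),\qquad |V(x)|\le C\jb x^{-\rho},\quad\rho>\tfrac32,
\end{equation}
where $V$ is real and need not be radial. We take $\gamma\le\rho/2$, and $S(\lambda)$ denotes the scattering matrix of the pair $(H,H_C)$.

Write $V=vUv$ with $v=|V|^{1/2}$ and $U$ a function with values $\pm1$. For $\lambda\ge0$ put
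\[
M(\lambda)=U+vR_C(\lambda+i0)v,\qquad \Phi(\lambda)=\sqrt\pi\,\Gamma_C(\lambda)v .
\]
By Theorem \ref{thm:lap} and the resolvent identity, $M(\lambda)$ has the inverse $U-Uv(H-\lambda-i0)^{-1}vU$. The usual stationary formula reads $S(\lambda)=\Id-2i\Phi(\lambda)M(\lambda)^{-1}\Phi(\lambda)^*$. So $S$ is a norm continuous path on $[0,\infty]$ of unitaries in $\Id+\K$, where $\K$ denotes the compact operators on $L^2(\Sf^2)$, and $S(\infty)=\Id$.

In general $S(0)\ne\Id$, so $S$ does not itself define a class in $K_1(C_0(\R^+)\otimes\K)$. There is a natural way to close the path for each gap in the spectrum of $S(0)$.

\begin{defn}
Let $\theta\in(0,1)$ be such that $\e^{-2\pi i\theta}\notin\sigma(S(0))$. Let $\log_\theta$ be the branch of the logarithm which is cut along the ray through $\e^{-2\pi i\theta}$ and vanishes at $1$. Define
\[
S_\theta(\lambda)=\begin{cases}\exp\big(\lambda\log_\theta S(0)\big),&0\le\lambda\le1,\\ S(\lambda-1),&\lambda\ge1.\end{cases}
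\]
This defines a class $[S_\theta]\in K_1(C_0(\R^+)\otimes\K)$.
\end{defn}

The operator $D_+=-i(\lambda\partial_\lambda+\frac12)$ on $L^2(\R^+)\otimes L^2(\Sf^2)$ defines an odd $K$-homology class for the same algebra \cite[Section 4]{AR}. With $P_+$ its non-negative spectral projection, the pairing is
\[
\langle[S_\theta],[D_+]\rangle=\Index\big(P_+S_\theta P_++\Id-P_+\big).
\]
By the Gohberg--Krein theorem, in the variable $\log\lambda$, this is the winding number of $S_\theta$ as $\lambda$ decreases from $\infty$ to $0$. The winding number is the net number of eigenvalues which pass anticlockwise through any chosen point of the circle other than $1$. We call this number the spectral flow through the point.

\begin{thm}[Levinson's theorem]\label{thm:levinson}
Let $H$ be as in \eqref{eq:one}, and let $\theta\in(0,1)$ with $\e^{-2\pi i\theta}\notin\sigma(S(0))$. For all sufficiently large integers $n$,
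\[
\Nn\Big(-\frac{Q^2}{(n+\theta)^2}\Big)-\frac{n(n+1)(2n+1)}6=\langle[S_\theta],[D_+]\rangle .
\]
The conclusions of Corollary \ref{cor:rydberg} also hold for $H$, with $\Sigma_1=0$.
\end{thm}
\begin{proof}
For $\lambda\ge0$ and $\e^{-2\pi i\theta}\notin\sigma(S(\lambda))$, Lemma \ref{lem:algebra} allows us to define
\[
\xi(\theta,\lambda)=\Xi\big(\mathrm{Re}\,M(\lambda)-\cot(\pi\theta)\Phi(\lambda)^*\Phi(\lambda)\big).
\]
By Proposition \ref{prop:below}, with $\nu=n+\theta$,
\[
U+vR_C(-Q^2/\nu^2)v\to\mathrm{Re}\,M(0)-\cot(\pi\theta)\Phi(0)^*\Phi(0)
\]
in norm as $n\to\infty$, locally uniformly in $\theta$. Lemma \ref{lem:BS} with $A=H_C+Q^2/\nu^2$ shows that the left hand side of the asserted formula equals $\xi(\theta,0)$ for large $n$. The conclusions of Corollary \ref{cor:rydberg} follow as before.

Let $\mathrm{sf}(\theta,\lambda)$ be the spectral flow of $S$ through $\e^{-2\pi i\theta}$ as the energy decreases from $\infty$ to $\lambda$. Following \cite{P01}, we show that $\xi=\mathrm{sf}$. Both functions are locally constant on the open set where $\e^{-2\pi i\theta}\notin\sigma(S(\lambda))$. For fixed $\lambda$, both increase by $\dim\ker(S(\lambda)-\e^{-2\pi i\theta})$ across each $\theta\in(0,1)$. Their difference is therefore independent of $\theta$, and so it is a locally constant function of $\lambda\in[0,\infty)$. For fixed $\theta$ and large $\lambda$ both functions vanish, since $M(\lambda)\to U$ and $\Phi(\lambda)\to0$. Thus $\xi(\theta,0)=\mathrm{sf}(\theta,0)$.

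For $0\le\lambda\le1$ the spectrum of $S_\theta(\lambda)$ avoids $\e^{-2\pi i\theta}$. Hence $\mathrm{sf}(\theta,0)$ is the winding number of $S_\theta$, which is the pairing.
\end{proof}

\begin{rmk}
If $V$ is radial, we can restrict the proof to one partial wave. With $S=\e^{2i\delta_\ell}$ and $\delta_\ell$ continuous, it shows that the $j$-th eigenvalue has effective quantum number $j+\ell-\mu_\ell+o(1)$, where
\[
\mu_\ell=\frac1\pi\big(\delta_\ell(0)-\delta_\ell(\infty)\big).
\]
This is the classical Levinson--Seaton theorem \cite{Se58,Ro}. The expression which counts bound states for a short-range potential here gives the quantum defect, including its integer part.
\end{rmk}

\begin{cor}
Let $S^t$ be the scattering matrix for the potential $tV$. Then $S^t(\lambda)$ is norm continuous in $(t,\lambda)\in[0,1]\times[0,\infty]$. The pairing in Theorem \ref{thm:levinson} equals the spectral flow of $S^t(0)$ through $\e^{-2\pi i\theta}$ as $t$ increases from $0$ to $1$.
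\end{cor}
\begin{proof}
The operator $U+tvR_C(\lambda+i0)v$ is continuous and invertible on the whole rectangle, which gives the continuity. We have $S^t(\lambda)=\Id$ when $t=0$ or $\lambda=\infty$. The claim follows from the homotopy invariance of spectral flow.
\end{proof}

This differs from the short-range case, where the path of scattering operators must be discontinuous if the number of bound states changes \cite[Section 4]{AR}. With an attractive Coulomb tail the path is always continuous, and the count changes when an eigenvalue of $S^t(0)$ moves past the point $\e^{-2\pi i\theta}$.

\end{document}
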